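\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\OPT}{\mathit{OPT}}

\title{Optimal Approximation Ratios for\\ Dynamic Non-monotone Submodular Maximization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 2023, Banihashem, Biabani, Goudarzi, Hajiaghayi, Jabbarzade, and Monemizadeh gave the first fully dynamic algorithm for maximizing a non-monotone submodular function under a cardinality constraint $k$. Their ratio of $8+\eps$ has since been lowered to about $3.6$. We determine the optimal ratio. For every fixed $\eps>0$, we maintain a $(9/4+\eps)$-approximation with $k^2\,\mathrm{polylog}(n)$ amortized oracle queries per update, and we prove that $2^{o(k)}n^{o(1)}$ queries cannot give $9/4-\eps$. We also determine the optimal ratio for polylogarithmic query complexity: $\mathrm{polylog}(n)$ queries give $4+\eps$, whereas $4-\eps$ requires $k^{\Omega(\eps^2)}$ queries, even for directed cuts.
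\end{abstract}

\section{Introduction}
Submodular functions describe selection problems in which an item helps less as more items are chosen. Many of them are not monotone. Graph cuts are the basic example, and summarization objectives that penalize redundancy are another. When the available items keep changing, one wants to keep a good selection without solving the problem again after each change.

\paragraph{Our contribution.}
We study non-monotone submodular maximization under a cardinality constraint $k$, where elements of a universe of size $n$ are inserted and deleted. Chen and Peng~\cite{CP} asked whether the algorithms or the hardness results for dynamic monotone maximization extend to this setting. Banihashem et al.~\cite{B23} answered the algorithmic half with an $(8+\eps)$-approximation that makes $\tilde O(k^2)$ queries per update. They also obtained a $(10+\eps)$-approximation with polylogarithmically many queries, conditional on a suitable thresholding algorithm. With query complexity polynomial in $k$, the ratio was later improved to $5.83$~\cite{B25} and to about $3.6$~\cite{B26}. This leaves the following question.

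\medskip
\noindent\textbf{Open problem:} What is the best ratio achievable with $\mathrm{poly}(k,\log n)$ queries per update? What is it with $\mathrm{polylog}(n)$ queries?
\medskip

We show that the answers are $9/4$ and $4$.

\begin{theorem}[Algorithms]\label{thm:alg}
Let $f:2^V\to\mathbb R_{\ge0}$ be submodular, let $n=|V|\ge k$, and let $0<\eps\le1/2$. There are dynamic algorithms with the following ratios and expected amortized query complexities:
\begin{itemize}
\item[(a)] ratio $9/4+\eps$, with $k^2(\eps^{-1}\log n)^{O(\eps^{-3})}$ queries;
\item[(b)] ratio $4+\eps$, with $(\eps^{-1}\log n)^{O(\eps^{-3})}$ queries;
\item[(c)] ratio $2+\eps$, with $\eps^{-O(k)}\log^2 n$ queries.
\end{itemize}
\end{theorem}

\begin{theorem}[Lower bounds]\label{thm:lb}
For every $\eps\in(0,1)$ there is $c>0$ such that the following hold for all sufficiently large $k$, even for randomized algorithms that know the update sequence in advance.
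\begin{itemize}
\item[(a)] If $n\ge k^{1/c}$, ratio $9/4-\eps$ requires $\min\{n,2^k\}^{c}$ expected amortized queries.
\item[(b)] If $n\ge k$, ratio $4-\eps$ requires $k^{\Omega(\eps^2)}$ expected amortized queries. This holds for weighted directed cut functions with at most $k$ active elements.
\end{itemize}
\end{theorem}

Taking $k=\lceil\log_2n\rceil$ in part (a) and $k=n$ in part (b) gives the following picture, up to $\eps$.
\begin{center}
\begin{tabular}{ccc}
\toprule
Ratio & Queries that achieve it & Queries that cannot beat it\\
\midrule
$4$ & $\mathrm{polylog}(n)$ & $n^{o(1)}$\\
$9/4$ & $k^2\,\mathrm{polylog}(n)$ & $2^{o(k)}n^{o(1)}$\\
$2$ & $2^{O(k)}\log^2n$ & $n^{o(1)}$ for large fixed $k$~\cite{CP}\\
\bottomrule
\end{tabular}
\end{center}

Our main algorithmic idea is to replace the usual fixed threshold by a \emph{price}. The price rises when a solution takes elements faster than a comparison set does. To run this rule one must guess when the elements of the comparison set appear. We can afford all guesses because our data structure presents the elements in only polylogarithmically many phases.

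The guessing has a cost. The exponent of $\log n$ in (a) and (b) depends on $\eps$, whereas earlier query bounds are polynomial in $1/\eps$ and can be independent of $n$. Theorem~\ref{thm:alg}(c) is a dynamic version of a streaming result of Alaluf et al.~\cite{AEFNS}, and we use it for small $k$.

\subsection{Preliminaries}
\paragraph{Submodular maximization.}
Write $\Delta(v|S)=f(S\cup\{v\})-f(S)$ and $x^+=\max\{x,0\}$. The function $f$ is submodular if $\Delta(v|A)\ge\Delta(v|B)$ whenever $A\subseteq B$ and $v\notin B$. If a set is built one element at a time, the \emph{gain} of an element is its marginal value when it is added. We use four standard facts.

\begin{lemma}\label{lem:facts}
Let $f$ be nonnegative and submodular, and let $S$ be built with gains $m(v)$.
\begin{itemize}
\item[(i)] If $X\subseteq S$ and $Y\cap X=\emptyset$, then $f((S\setminus X)\cup Y)\ge f(S\cup Y)-\sum_{v\in X}m(v)$.
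\item[(ii)] If $|S|\ge k$, the $k$ elements of largest gain have value at least $kf(S)/|S|$.
\item[(iii)] If a random $R\subseteq S$ contains each element of $S$ with probability $p$, not necessarily independently, then $\E f(Y\cup R)\ge(1-p)f(Y)+pf(Y\cup S)$ for every $Y$.
\item[(iv)] If $Z_1,\dots,Z_r$ are disjoint, then $\frac1r\sum_if(Y\cup Z_i)\ge(1-\frac1r)f(Y)$ for every $Y$.
\end{itemize}
\end{lemma}
\begin{proof}
For (i), put the elements of $X$ back in their original order. Each joins a superset of its predecessors. Part (ii) follows from (i) and $f(\emptyset)\ge0$. Part (iii) is the sampling lemma of~\cite{FMV}. For (iv), submodularity gives $\sum_i(f(Y\cup Z_i)-f(Y))\ge f(Y\cup\bigcup_iZ_i)-f(Y)\ge-f(Y)$.
\end{proof}

\paragraph{Query access model.}
As in~\cite{B23}, an oracle returns $f(S)$ for any $S\subseteq V$. Our algorithms query only elements that have already been inserted, including some that have since been deleted. Our lower bounds allow arbitrary queries.

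\paragraph{Dynamic model.}
The set $V_t$ of \emph{active} elements starts empty, and each update inserts or deletes one element. Let $\OPT_t=\max\{f(S):S\subseteq V_t,\ |S|\le k\}$. An algorithm has ratio $\alpha$ if, for every $t$, it reports $S_t\subseteq V_t$ with $|S_t|\le k$ and $\E f(S_t)\ge\OPT_t/\alpha$.

\paragraph{Query complexity.}
The expected amortized query complexity is at most $q$ if any $U$ updates cost at most $qU$ queries in expectation. We count only queries.

\paragraph{Oblivious adversarial model.}
The function and the updates are fixed before the algorithm draws its random bits.

\subsection{Related Work}
\paragraph{Offline algorithms.}
Buchbinder and Feldman~\cite{BF} obtained a $0.401$ fraction of the optimum. Aggarwal raised this to $4/9$ through a first-order inequality (see~\cite{AL,Agg}), which we use in Lemma~\ref{lem:complete}. Aggarwal and Du~\cite{AD} then reached $2\sqrt3-3$, that is, ratio $2.155$. These results apply to a cardinality constraint through the multilinear extension. Hence Theorem~\ref{thm:lb}(a) shows that the dynamic problem is strictly harder than the offline one. Offline, a $0.478$ fraction requires exponentially many queries~\cite{OV,Qi}.

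\paragraph{Streaming algorithms.}
Alaluf et al.~\cite{AEFNS} keep several disjoint threshold solutions and run an offline algorithm on their union. An offline ratio $\alpha$ becomes $1+\alpha+\eps$. This gives $2+\eps$ with exhaustive search, but only $3.155$ with~\cite{AD}. We borrow their disjoint solutions and their post-processing step, and our prices avoid the additive loss.

\paragraph{Dynamic algorithms.}
For monotone functions, ratio $2+\eps$ is achievable~\cite{Lat,Mon}, even with polylogarithmically many queries~\cite{Lat,B23m}. Any smaller constant requires $n^{\Omega(1)}/k^3$ queries~\cite{CP}. The closest non-monotone results are~\cite{B23,B25,B26}. Without a constraint, a random subset has ratio $4$, and Hajiaghayi~\cite{Haj} maintains a $1/4+\Omega(K^{-2})$ fraction of the optimum with $\tilde O_K(n^{1/K})$ queries. The constraint is vacuous in Theorem~\ref{thm:lb}(b), so a polynomial cost is necessary for that problem too.

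\section{Dynamic algorithm}\label{sec:alg}
The three parts of Theorem~\ref{thm:alg} are variants of one algorithm. We assume that $1/\eps\ge10$ is an integer. In variants (a) and (b) we also assume $k\ge\eps^{-3}$. For smaller $k$, variant (c) already meets their query bounds.

By the usual guessing of the optimal value (Appendix~\ref{app:guess}), we may assume that $\Delta(v|\emptyset)\le1$ for all $v$. It then suffices to bound the queries at all times and to prove the following lemma.

\begin{lemma}[Approximation guarantee]\label{lem:approx}
If $\OPT_t\le1$, then $\E f(S_t)\ge\kappa\,\OPT_t-O(\eps)$, where $\kappa$ is $4/9$, $1/4$ and $1/2$ in variants (a), (b) and (c), respectively.
\end{lemma}

\paragraph{Runs and bins.}
Let $L=\lceil\log_2(n+1)\rceil$ and $H=2(L+1)\eps^{-7}$. The algorithm has levels $L,L-1,\dots,0$, in this order, and each level consists of $H$ consecutive \emph{phases}. A \emph{run} consists of $r$ disjoint sets, called \emph{bins}, and a rule that gives each bin a nonnegative price depending on its size and the current phase. Bins start empty. A bin $Z$ is \emph{open} while $f(Z)-f(\emptyset)<3$.

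To \emph{scan} an element $v$, we do the following in every run. We find the open bin $Z$ for which $\Delta(v|Z)$ minus the price of $Z$ is largest. If this difference is positive, we add $v$ to $Z$ and record its gain. Gains lie in $(0,1]$, so every bin has total gain less than $4$.

We take $r=2$ in variant (b), and $r=1/\eps$ otherwise. Let $\Lambda$ be the number of bins over all runs.

\paragraph{Prices.}
In variants (a) and (b), put $s=\eps^3k\ge1$ and $\theta=(\eps k)^{-2}$. A \emph{schedule} is a nondecreasing map $J$ from the phases to $\{0,s,2s,\dots,k\}$. There is one run for each schedule. In phase $j$ of this run, a bin $Z$ has price
\[
\theta\,\bigl(|Z|-J(j)\bigr)^+ .
\]
A schedule is determined by the phase, if any, in which it first reaches each value. Hence $\Lambda\le r((L+1)H+1)^{\eps^{-3}}=(\eps^{-1}\log n)^{O(\eps^{-3})}$.

In variant (c) there is one run for each $\tau\in\{\eps,2\eps,\dots,1\}$. A bin has price $\tau/k$ while it has fewer than $k$ elements, and infinite price afterwards. Here $\Lambda=\eps^{-2}$.

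\paragraph{Handling updates.}
Algorithm~\ref{alg:update} rebuilds level $\ell$ once every $2^\ell$ updates. Deleted elements stay in their bins until their level is rebuilt, as in~\cite{Lat,B23m}. To limit the harm they cause, level $\ell$ lets each element contribute an expected gain of at most $\gamma_\ell=\eps/(L2^\ell)$. Sampling with probability inverse to the gain was used for deletion-robust coresets in~\cite{ZTG}.

\begin{algorithm}[h]
\caption{Processing the $t$-th update}\label{alg:update}
\begin{algorithmic}[1]
\State Let $\ell^*\le L$ be largest such that $2^{\ell^*}$ divides $t$. Undo all scans made at levels $\ell^*,\dots,0$.
\For{$\ell=\ell^*$ down to $0$}
\State Let $X_\ell$ be the set of active elements not scanned at a level above $\ell$.
\State Assign each element of $X_\ell$ to an independent, uniformly random phase of level $\ell$.
\For{$v\in X_\ell$, in order of phase}
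\State Compute the total gain $w$, over all runs, that scanning $v$ now would create.
\If{$\ell=0$ or $w\le\gamma_\ell$} scan $v$.
\Else{} scan $v$ with probability $\gamma_\ell/w$, and otherwise \emph{defer} it.
\EndIf
\EndFor
\EndFor
\State Extract and report $S_t$.
\end{algorithmic}
\end{algorithm}

\paragraph{Extracting $S_t$.}
Let $C$ be the set of active elements that lie in some bin. We report the best of the following candidates.
\begin{itemize}
\item[(a)] For each bin $Z$, the set $\textsc{Complete}(Z\cap V_t,C)$ of Lemma~\ref{lem:complete}.
\item[(b)] For each bin, its $k$ active elements of largest recorded gain, or all of them if there are fewer.
\item[(c)] Every subset of $C$ with at most $k$ elements.
\end{itemize}
Lemma~\ref{lem:price} will show that bins have at most $(1+4\eps)k$ elements, so $|C|\le2k\Lambda$.

\begin{lemma}\label{lem:complete}
Let $k\ge\eps^{-3}$ and $B\subseteq C\subseteq V_t$, with $|B|\le(1+4\eps)k$ and $|C|\le2k\Lambda$. There is a procedure $\textsc{Complete}(B,C)$ that makes $O(k^2\Lambda^4\eps^{-3})$ queries and returns $S\subseteq C$ with $|S|\le k$. If $\OPT_t\le1$, then for every $A\subseteq C$ with $|A|\le k$ and $|A|+|B|\le(1+4\eps)k$,
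\[
\E f(S)\ge\tfrac49\bigl(f(A\cup B)+f(B)\bigr)-O(\eps).
\]
\end{lemma}
The proof is in Appendix~\ref{app:complete}. The term $f(B)$ will pay for the optimal elements that are missing from $C$.

\paragraph{Analysis.}
After each update, the bins are the result of scanning a sequence of distinct elements. This sequence contains all of $V_t$, because level $0$ defers nothing. Let $D$ be the total recorded gain of inactive elements, summed over all bins.

\begin{lemma}\label{lem:levels}
At every time, $\E D\le\eps$. Apart from extraction, Algorithm~\ref{alg:update} makes $O(\Lambda^2L^2/\eps)$ expected amortized queries.
\end{lemma}
\begin{proof}
At time $t$, level $\ell$ was last built at time $t_\ell=2^\ell\lfloor t/2^\ell\rfloor$. Its inactive elements lie in $V_{t_\ell}\setminus V_t$. This set does not depend on the random bits and has fewer than $2^\ell$ elements. For $\ell\ge1$, each of them contributed an expected gain of at most $\gamma_\ell$ in that build. Thus $\E D\le\sum_{\ell=1}^L2^\ell\gamma_\ell=\eps$.

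Consider one build of a level $\ell\ge1$. Given the past, an element with $w>\gamma_\ell$ adds expected gain exactly $\gamma_\ell$, and only such elements can be deferred. The total gain never exceeds $4\Lambda$. So the expected number of deferred elements is at most $4\Lambda/\gamma_\ell$.

For $\ell<L$, each element of $X_\ell$ was deferred by the latest build of level $\ell+1$ or was inserted after that build. Also $|X_L|\le2^L$. Therefore $\E|X_\ell|=O(\Lambda L2^\ell/\eps)$ for all $\ell$. Each element costs $O(\Lambda)$ queries, and level $\ell$ is built $\lfloor U/2^\ell\rfloor$ times in $U$ updates. Summing over the levels proves the bound.
\end{proof}

The next lemma is the key step. For any set $T$ that is spread over the phases, it finds a run whose bins are hardly larger than $T$ and gain enough to cover the prices offered to $T$. For a bin $Z$, let $p_Z(v)$ be its price just before $v$ is scanned. For $X\subseteq Z$, let $m_Z(X)$ be the total gain of $X$ in $Z$.

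\begin{lemma}[Prices]\label{lem:price}
In variants (a) and (b), every bin has at most $(1+4\eps)k$ elements. Moreover, let $T$ be a set of at most $k$ scanned elements, with at most $s$ in each phase. Then there is a run in which every bin $Z$ satisfies
\[
|Z|\le|T|+4\eps k
\qquad\text{and}\qquad
\sum_{v\in T\setminus Z}p_Z(v)\le m_Z(Z\setminus T)+3\eps .
\]
\end{lemma}
\begin{proof}
For an integer $d$, let $\Phi(d)=\theta d^+(d^+-1)/2$. Then $\Phi(d+1)-\Phi(d)=\theta d^+$. Also, $\Phi(d)\le9/2$ implies $d\le3\eps k+1\le4\eps k$.

Every price is at least $\theta(|Z|-k)^+$, and gains exceed prices. Hence $\Phi(|Z|-k)\le m_Z(Z)<4$, which proves the first claim.

For the second claim, let $J(j)$ be the number of elements of $T$ scanned before phase $j$, rounded down to a multiple of $s$. Fix a bin of the run with schedule $J$. As the scans proceed, let $d$ be the current size of the bin minus the number of elements of $T$ scanned so far. During phase $j$, the latter number lies in $[J(j),J(j)+2s]$. So just before any $v$ is scanned,
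\[
\theta d^+\le p_Z(v)\le\theta d^++2\theta s .
\]
Scanning $v\in Z\setminus T$ raises $\Phi(d)$ by $\theta d^+\le p_Z(v)$, which is less than the gain of $v$. Scanning $v\in T\setminus Z$ lowers it by $\theta(d-1)^+\ge p_Z(v)-3\theta s$. Other scans do not change $d$. Since $\theta sk=\eps$, summing gives
\[
\Phi(|Z|-|T|)+\sum_{v\in T\setminus Z}p_Z(v)\le m_Z(Z\setminus T)+3\eps\le9/2 .
\]
Both terms on the left are nonnegative, and both conclusions follow.
\end{proof}

The lemma is deterministic and all schedules are run together. We may therefore choose $T$ after seeing the outcome of all runs.

\begin{proof}[Proof of Lemma~\ref{lem:approx}]
Fix an optimal set $S^*$ at time $t$, independently of the random bits, and let $M=f(S^*)\le1$. Call the state \emph{good} if $D<1$ and, in variants (a) and (b), no phase scans more than $s$ elements of $S^*$.

The expected number of pairs in $S^*$ scanned in a common phase is at most $(L+1)k^2/(2H)=\eps s^2/4$. A phase with more than $s\ge1$ elements of $S^*$ yields at least $s^2/4$ pairs. By Markov's inequality and Lemma~\ref{lem:levels}, the state is good with probability at least $1-2\eps$. As $f\ge0$ and $\E D\le\eps$, it suffices to obtain expected value $\kappa M-O(\eps+D)$ from each good state.

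By Lemma~\ref{lem:facts}(i), every bin $Z$ satisfies
\begin{equation}\label{eq:dead}
f((Z\cap V_t)\cup Y)\ge f(Z\cup Y)-D\qquad\text{for all }Y\subseteq V_t .
\end{equation}
Since $|Z|\le2k$, Lemma~\ref{lem:facts}(ii) gives $f(Z\cap V_t)\le2$. So $f(Z)<3$ in a good state, and all bins were open during all scans. In particular, if a run does not take a scanned element $v$, then $\Delta(v|Z)\le p_Z(v)$ for each of its bins $Z$.

\emph{Variant (a).} Let $A=S^*\cap C$ and $T=S^*\setminus C$. No bin meets $T$. Take the run that Lemma~\ref{lem:price} gives for $T$. By Lemma~\ref{lem:facts}(iv), one of its bins $Z$ has $f(S^*\cup Z)\ge M-\eps$. Then
\[
M-\eps\le f(A\cup Z)+\sum_{v\in T}p_Z(v)\le f(A\cup Z)+f(Z)+3\eps .
\]
For $B=Z\cap V_t$, inequality~\eqref{eq:dead} gives $f(A\cup B)+f(B)\ge M-4\eps-2D$. Moreover, $|A|+|B|\le|A|+|T|+4\eps k\le(1+4\eps)k$. Lemma~\ref{lem:complete} now gives expected value $\frac49M-O(\eps+D)$.

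\emph{Variant (b).} Let $Z,Z'$ be the bins of the run that Lemma~\ref{lem:price} gives for $T=S^*$. We charge each bin to the other, as in the twin greedy algorithm~\cite{HCCW}. If $v$ went to $Z'$, the scanning rule gives $\Delta(v|Z)\le p_Z(v)+m_{Z'}(\{v\})$. Hence
\[
f(S^*\cup Z)-f(Z)\le\sum_{v\in S^*\setminus Z}p_Z(v)+m_{Z'}(Z'\cap S^*)
\le m_Z(Z\setminus S^*)+m_{Z'}(Z'\cap S^*)+3\eps .
\]
Add the same inequality with the bins exchanged. With Lemma~\ref{lem:facts}(iv), this gives
\[
M\le f(S^*\cup Z)+f(S^*\cup Z')\le2f(Z)+2f(Z')+6\eps .
\]
So one bin has value at least $M/4-2\eps$. Extraction removes its inactive elements, and then at most a $4\eps$ fraction of the others, namely those of smallest gain. By Lemma~\ref{lem:facts}(i), this loses at most $D+16\eps$.

\emph{Variant (c).} We follow~\cite{AEFNS}. Take a run with $M/2\le\tau\le M/2+\eps$. If one of its bins has $k$ elements, then $f(S_t)\ge\tau-D$ by~\eqref{eq:dead}. Otherwise all its prices were $\tau/k$. Define $A$ and $T$ as in variant (a), and let $b=|T|/k$. By Lemma~\ref{lem:facts}(iv), some bin $Z$ of the run satisfies
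\[
bM+(1-b)f(T)-\eps\le bf(S^*\cup Z)+(1-b)f(T\cup Z)\le bf(A\cup Z)+(1-b)f(Z)+b\tau .
\]
Let $B=Z\cap V_t$. Using $f(T)\ge M-f(A)$ and~\eqref{eq:dead}, we get
\[
\bigl[bf(A\cup B)+(1-b)f(A)\bigr]+(1-b)f(B)\ge(2-b)M/2-2\eps-D .
\]
Place the elements of $B$ in distinct slots among $k$ slots, choose $|T|$ slots uniformly, and add their contents to $A$. The result is always a candidate, so Lemma~\ref{lem:facts}(iii) bounds the bracket by $f(S_t)$. Also $f(B)\le f(S_t)$. Thus $f(S_t)\ge M/2-2\eps-D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Extraction costs $O(k^2\Lambda^5\eps^{-3})$ queries in variant (a) and $\Lambda$ queries in variant (b). In variant (c) we have $|C|\le k/\eps^2$, so it costs at most $(e/\eps^2)^k$. Add the cost in Lemma~\ref{lem:levels} and multiply by the factor $O(\log(k/\eps))$ from Appendix~\ref{app:guess}. The ratios follow from Lemma~\ref{lem:approx} after dividing $\eps$ by a constant.
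\end{proof}

\section{Lower bounds}\label{sec:lb}
Both proofs traverse a tree, as in~\cite{CP}. Take a complete $d$-ary tree with the root at depth $1$ and the leaves at depth $m$. A node at depth $j$ owns a \emph{batch} of $N_j=d^{m-j+1}$ items. We traverse the tree depth first, inserting a batch on entering its node and deleting it on leaving. At a leaf, the active batches are those on the path $v_1,\dots,v_m$ from the root.

The update sequence is fixed, and only $f$ is random. The \emph{score} of an algorithm is the average value of its outputs at the leaves. To \emph{stop} an algorithm at $Q$ queries means to report $\emptyset$ from the moment it would exceed $Q$ queries. We pad the universe to size $n$ with elements that are never inserted and that $f$ ignores. After rescaling $\eps$, it suffices to rule out the fractions $1/4+\eps$ and $4/9+\eps$ of the optimum.

\subsection{Ratio 4}
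We combine an acyclic graph that has no large directed cut (compare~\cite{ABGLS}) with a counting argument in the spirit of the static bound of~\cite{LFKK}.

\begin{lemma}\label{lem:dag}
Let $r\ge2$ and $m=r^2+r-1$. Choose one of the $r^2$ intervals of $r$ consecutive integers in $[m]$ uniformly, and then a uniform pair $i<j$ in it. Let $w_{ij}$ be the probability of this pair. Then $\sum_{i<j}w_{ij}x_j(1-x_i)\le1/4+1/r$ for all $x\in[0,1]^m$.
\end{lemma}
\begin{proof}
Write $x_j(1-x_i)=\frac12[x_j(1-x_i)+x_i(1-x_j)]+\frac12(x_j-x_i)$. Within one interval, the brackets sum to at most $(\sum x_i)(r-\sum x_i)\le r^2/4$. So the first term has mean at most $r/(4(r-1))\le1/4+1/(2r)$. For fixed positions of $i$ and $j$ within the interval, $x_j-x_i$ telescopes over the $r^2$ intervals to at most $r$. So the second term has mean at most $1/(2r)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lb}(b)]
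Let $r=\lceil5/\eps\rceil$, and take $m$ and $w$ from Lemma~\ref{lem:dag}. Items are single elements, so there are $n_0=md^m$ of them. Let $d$ be the largest multiple of $r$ with $n_0\le k$.

Split each batch into blocks of $r$ elements. Each non-root node $u$ picks one uniform element from each block of its parent's batch, and all picks are independent. Call these elements the \emph{sinks} of $u$. For a set $S$, let $x_v$ be the fraction of the batch of $v$ that lies in $S$, and let $y_u$ be the fraction of the sinks of $u$ that lie in $S$. Writing $v_i$ for the node at depth $i$ on the path to $v$, define
\[
f(S)=\sum_{j=2}^m\ \sum_{v\text{ at depth }j}\ \sum_{i<j}w_{ij}\,x_v\,(1-y_{v_{i+1}}).
\]
This is a weighted directed cut function. At a leaf, every feasible set has value at most $1$. Taking all active elements except the sinks of $v_2,\dots,v_m$ gives value at least $1-1/r$.

Fix a feasible output for each leaf, independently of the sinks. At each leaf $\E y_{v_{i+1}}=x_{v_i}$, so the expected score is at most $1/4+1/r$ by Lemma~\ref{lem:dag}. The score is a constant plus a sum of independent terms, one for each pick. There are at most $md^{m+1}/r$ picks. A node at depth $i+1$ lies on the paths to a $d^{-i}$ fraction of the leaves, so each of its picks affects the score by at most $d^{-i}r/N_i=r/d^{m+1}$. By Hoeffding's inequality, the score exceeds $1/4+2/r$ with probability at most $\exp(-2d^{m+1}/(mr^3))$.

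The values of $f$ lie in $[0,n_0]$ and are multiples of $(r^2\binom r2d^{2m})^{-1}$. For large $d$ there are at most $n_0^4$ such values. Stop the algorithm at $Q=\lfloor d^{m+1}/(4mr^3\ln n_0)\rfloor$ queries and fix its random bits. It then has at most $n_0^{4Q}$ possible output sequences. A union bound over them shows that its expected score is at most $1/4+2/r+o(1)$ as $d\to\infty$.

Suppose that an algorithm obtains a $1/4+\eps$ fraction with at most $Q/r$ expected queries in total. It is stopped with probability at most $1/r$. So its stopped version has expected score at least $(1/4+\eps)(1-1/r)-1/r\ge1/4+3/r$, a contradiction. There are $2n_0$ updates, so the amortized cost is $\Omega_\eps(d/\log d)$. This exceeds $k^{1/(2m)}$ for large $k$, and $m=O(\eps^{-2})$.
\end{proof}

\subsection{Ratio 9/4}
We place two copies of a tree coverage function, of the kind used in~\cite{CP}, inside the gadget of Oveis Gharan and Vondr\'ak~\cite{OV}. The algorithm cannot tell the copies apart, so it spends half of its budget on each. We tune the tree so that half of the budget covers only one third of the weight.

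Let $r$ be a large constant, $m=r^2$ and $h=\lfloor k/(m+1)\rfloor$. For large $k$ we have $k\le(m+2)h$. We write $o_r(1)$ for quantities that depend only on $r$ and vanish as $r\to\infty$. Constants in $O(\cdot)$ may depend on $r$.

\paragraph{The instance.}
Each item is now a \emph{group} of $h$ pairs of elements. One more group, the \emph{head}, is inserted first and never deleted. There are two kinds of hidden choices, all independent.
\begin{itemize}
\item In each pair, a fair coin colors one element red and the other blue.
\item Each non-leaf node maps its children to groups in its own batch by a uniformly random injection. We write $\pi(u)$ for the image of the child $u$.
\end{itemize}
If $v_1,\dots,v_j$ is a path from the root, the \emph{ancestors} of a group in the batch of $v_j$ are $\pi(v_2),\dots,\pi(v_j)$.

Put $\rho_j=(1-j/(m+r))^{2/3}$ for $0\le j\le m$. Mark each group at depth $j$ independently with probability $p_j=1-\rho_j/\rho_{j-1}$. Let $R$ be the set of marked groups with no marked ancestor. With $\beta=1-1/r$, define
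\[
\varphi(x)=\E_R\Bigl[1-\prod_{g\in R}(1-\beta x_g)\Bigr].
\]
For a set $S$, let $x_g$ and $y_g$ be the fractions of the red and of the blue elements of $g$ that lie in $S$. Let $a$ and $b$ be these fractions for the head. Put $\bar x=(x+y)/2$ and $\bar a=(a+b)/2$, and define
\[
F=\tfrac12(1-b)\bigl(a+\varphi(x)\bigr)+\tfrac12(1-a)\bigl(b+\varphi(y)\bigr),
\qquad
\bar F=(1-\bar a)\bigl(\bar a+\varphi(\bar x)\bigr).
\]
Both take values in $[0,1]$, and $\bar F$ does not depend on the colors.

\begin{lemma}\label{lem:gap}
Consider a leaf with path $v_1,\dots,v_m$. Some feasible set has $a=1$, $b=0$ and $F\ge1-o_r(1)$. Every feasible set that avoids the groups $\pi(v_2),\dots,\pi(v_m)$ has $\bar F\le4/9+o_r(1)$.
\end{lemma}
\begin{proof}
Take the red elements of the head, of $\pi(v_2),\dots,\pi(v_m)$, and of one group of the leaf. This set has $(m+1)h\le k$ elements. If any of its $m$ non-head groups is marked, the highest marked one lies in $R$. So $\varphi(x)=\beta(1-\rho_m)=1-o_r(1)$, which proves the first claim.

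For the second claim, let $\nu_j$ be the sum of $\bar x_g$ over the batch of $v_j$. Then $\sum_j\nu_j\le k/(2h)\le(m+2)/2$. Let $I$ be the depth of the first marked group among $\pi(v_2),\dots,\pi(v_m)$, with $I=m$ if there is none. We have $\Pr[I=i]\ge q_i:=\rho_{i-1}-\rho_i$. Given $I=i$, the groups that the set meets at depth $j\le i$ lie in $R$ independently with probability $p_j$, and deeper ones do not lie in $R$.

Let $\lambda_j=\ln(\rho_{j-1}/\rho_j)$. We use $1-p_j\beta z\ge e^{-\lambda_jz}$ for $z\in[0,1]$, and then the tangent to $e^{-u}$ at $u=-\frac12\ln\rho_i$:
\[
1-\varphi(\bar x)\ge\sum_{i=1}^mq_i\,e^{-\sum_{j\le i}\lambda_j\nu_j}
\ge\sum_{i=1}^mq_i\sqrt{\rho_i}\,\bigl(1-\tfrac12\ln\rho_i\bigr)-\sum_{j=1}^m\nu_j\lambda_j\sum_{i\ge j}q_i\sqrt{\rho_i}.
\]
The first sum on the right is a Riemann sum that tends to $\int_0^1\sqrt z\,(1-\frac12\ln z)\,dz=8/9$. In the second, $\sum_{i\ge j}q_i\sqrt{\rho_i}\le\frac23\rho_{j-1}^{3/2}$, so
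\[
\lambda_j\sum_{i\ge j}q_i\sqrt{\rho_i}
\le\frac{2}{3(m+r-j)}\cdot\frac{2(m+r-j+1)}{3(m+r)}
\le\frac49\cdot\frac{1+1/r}{m+r}=\frac4{9m}.
\]
Therefore $\varphi(\bar x)\le\frac19+\frac29+o_r(1)$, and $\bar F\le(1+\varphi(\bar x))^2/4\le4/9+o_r(1)$.
\end{proof}

We next perturb $F$ so that a typical query reveals nothing about the colors and a large query reveals nothing about $\pi$. This adapts Vondr\'ak's smoothing~\cite{Von} so that the constants do not depend on the number of groups. The proof is in Appendix~\ref{app:smooth}.

\begin{lemma}\label{lem:smooth}
There are constants $\mu_0\ge m+2$ and $c_0>0$, depending only on $r$, and nonnegative submodular functions $f,\bar f$ on the whole universe, with the following properties.
\begin{itemize}
\item[(i)] $\bar f(S)$ is a fixed function of $|S|$, $\bar a$ and $\bar F(S)$. If $|S|\ge\mu_0h$, it depends only on $\bar a$.
\item[(ii)] If $|S|\le k$, then $\bar f(S)\le\bar F(S)+1/r$ and $f(S)\le2$. If also $a=1$ and $b=0$, then $f(S)\ge F(S)$.
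\item[(iii)] For large $h$ and any fixed $\pi$ and $S$, the probability over the colors that $f(S)\ne\bar f(S)$ is at most $e^{-c_0h}$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lb}(a)]
Let $d=\lfloor\min\{n,2^k\}^{8c}\rfloor$, where $c>0$ is small in terms of $r$. The instance has $O(hd^m)$ elements and $U=O(hd^m)$ updates. For small $c$, large $k$ and $n\ge k^{1/c}$, it has at most $n$ elements, $d\ge k^7$, and $hd^{m+1}e^{-c_0h}=o(1)$ as $k\to\infty$.

Suppose that an algorithm obtains a $4/9+\eps$ fraction with at most $\sqrt d$ expected amortized queries. Stop it at $Q=\lceil r\sqrt d\,U\rceil$ queries. This happens with probability at most $1/r$. By Lemmas~\ref{lem:gap} and~\ref{lem:smooth}(ii), its expected score on $f$ is still at least $4/9+\eps-o_r(1)$.

Now fix its random bits and run it on $\bar f$. Its queries and outputs are then independent of the colors. By Lemma~\ref{lem:smooth}(iii) and a union bound, $f$ and $\bar f$ agree on all of them with probability $1-o(1)$. In that event the run on $f$ is identical. So it suffices to bound the score on $\bar f$.

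We simulate this run with \emph{tests} of the form ``is $\pi(u)=g$?''. Queries of size at least $\mu_0h$ need no tests. For a smaller query $S$, the value $\bar F(S)$ depends on $\pi$ only through the law of $R$ on the groups that $S$ meets. The ancestors of these groups are the $\pi(u)$ for known nodes $u$. They have known depths and are distinct for distinct $u$. So this law is determined once we know which ancestors coincide with which groups met by $S$. That takes at most one test for each pair of groups met by $S$.

At each leaf we also test whether the output meets $\pi(v_2),\dots,\pi(v_m)$, which takes at most $k$ tests. The total number of tests is at most $Y=(Q+d^{m-1})(\mu_0h)^2=O(h^3d^{m+1/2})$.

Call a node $u$ \emph{exposed} once a test on it succeeds. Consider the nodes at depth $j+1$, and note that $N_j\ge d^2$. At most $2Y/N_j$ of them receive more than $N_j/2$ tests. Suppose that $u$ is not yet exposed and has received at most $N_j/2$ tests. Given the history and all other values of $\pi$, the group $\pi(u)$ is uniform among at least $N_j/2-d\ge N_j/4$ groups. So the next test on $u$ succeeds with probability at most $4/N_j$. In expectation, at most $6Y/N_j$ nodes at depth $j+1$ are therefore exposed.

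Each such node lies on the paths to a $d^{-j}$ fraction of the leaves. Hence the expected fraction of leaves with an exposed node on their path is at most $6mY/d^{m+1}=O(h^3/\sqrt d)=o(1)$. At all other leaves, Lemma~\ref{lem:gap} applies to the output. The expected score is thus at most $4/9+o_r(1)+o(1)$. Taking $r$ large in terms of $\eps$, and then $k$ large, gives a contradiction. Finally, $\sqrt d\ge\min\{n,2^k\}^c$.
\end{proof}

\section{Conclusion}
The optimal ratio for dynamic non-monotone submodular maximization under a cardinality constraint is $9/4$ with $\mathrm{poly}(k,\log n)$ queries per update, and $4$ with $\mathrm{polylog}(n)$ queries. We do not know whether these ratios can be approached at a cost polynomial in $1/\eps$. The optimal ratio with $k^{\gamma}\,\mathrm{polylog}(n)$ queries, for $0<\gamma<2$, also remains open.

\appendix
\section{Guessing the optimal value}\label{app:guess}
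As in~\cite{Lat,B23}, we keep one copy of the algorithm for each $G=2^i$, $i\in\mathbb Z$, created when first needed. This copy works with $f/G$. It receives, and counts, only the updates of elements $v$ with $\eps G/k<\Delta(v|\emptyset)\le G$. Each update therefore reaches $O(\log(k/\eps))$ copies. We report the best of $\emptyset$ and the copies' current outputs, whose values are stored.

Suppose $\OPT_t>0$, and take $G$ with $\OPT_t\le G<2\,\OPT_t$. No active element has $\Delta(v|\emptyset)>G$. Removing the elements with $\Delta(v|\emptyset)\le\eps G/k$ from an optimal set loses at most $\eps G$. So the optimum of this copy, measured by $f$, lies in $[\OPT_t-\eps G,\,G]$. Applying Lemma~\ref{lem:approx} at its latest update gives expected value at least $(\kappa-O(\eps))\OPT_t$. If it has had no update, $\emptyset$ attains its optimum.

\section{Proof of Lemma~\ref{lem:complete}}\label{app:complete}
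Let $X=C\setminus B$ and $g(S)=f(B\cup S)$ for $S\subseteq X$. The first-order inequality below and its use in gradient ascent follow Aggarwal's $4/9$ analysis (see~\cite{AL,Agg}). We give a full proof because we need the term $g(\emptyset)$ and the query bound.

\paragraph{A first-order inequality.}
Given $x\in[0,1]^X$, number the elements $1,\dots,N$ so that $w_i=x_i(1-x_i)$ is nondecreasing. Let $R$ contain each $i$ independently with probability $z_i=x_i/(1+x_i)$. Subscripts on sets restrict them to a range of indices. Define
\[
u_i=\Delta_g(i\,|\,R_{<i}),\qquad v_i=\Delta_g(i\,|\,R_{<i}\cup X_{>i}),\qquad \zeta_i=(1-z_i)u_i+z_iv_i .
\]
We claim that for every $Y\subseteq X$ with indicator vector $y$,
\begin{equation}\label{eq:first}
\tfrac94\,\E g(R)\ge g(Y)+g(\emptyset)-\E\langle\zeta,y-x\rangle .
\end{equation}
Transform $Y$ into $R$ through the sets $R_{\le i}\cup Y_{>i}$. By submodularity, removing $i$ loses at most $u_i$, and adding $i$ loses at most $-v_i$. Both quantities are independent of whether $i\in R$. Therefore
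\begin{align*}
g(Y)-\E g(R)&\le\E\sum_i\bigl[y_i(1-z_i)u_i-(1-y_i)z_iv_i\bigr]\\
&=\E\langle\zeta,y-x\rangle+\sum_iz_i\E u_i-\sum_iw_i(1-z_i)\E v_i ,
\end{align*}
where we used $x_i(1-z_i)=z_i$. The middle term equals $\E g(R)-g(\emptyset)$. Let $b_i=\E g(R_{\le i}\cup X_{>i})\ge0$. The last term, with its sign, equals $\sum_iw_i(b_i-b_{i-1})$. As the $w_i$ are nonnegative and nondecreasing, summation by parts bounds it by $w_Nb_N\le\frac14\E g(R)$. This proves~\eqref{eq:first}.

\paragraph{The procedure.}
Let $\rho=\eps/(2\Lambda)$, $\eta=\eps^2/(48\Lambda^3)$ and $I=\lceil k/(\eta\eps)\rceil$. Let
\[
K=\Bigl\{x\in[\rho,1]^X:\ \sum_ix_i\le(1+5\eps)k-|B|\Bigr\}.
\]
Start with all coordinates equal to $\rho$. This point lies in $K$ because $\rho|X|\le\eps k$. Repeat the following $I$ times.
\begin{enumerate}
\item Draw $R$ and compute $\zeta$ for the current $x$.
\item Record $B\cup R$, reduced to $k$ elements by Lemma~\ref{lem:facts}(ii) if necessary.
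\item Replace $x$ by the Euclidean projection of $x+\eta\zeta$ onto $K$.
\end{enumerate}
Return the best recorded set. Each round costs $O(k\Lambda)$ queries, which gives the stated total.

\paragraph{Analysis.}
Assume $\OPT_t\le1$. By Lemma~\ref{lem:facts}(ii), $g\le W:=2\Lambda$, so $|\zeta_i|\le W$. Along any chain of sets, the positive gains of $g$ sum to at most $W-g(\emptyset)$ by Lemma~\ref{lem:facts}(i). Since $g\ge0$, the absolute gains sum to at most $2W$.

The $u_i$ with $i\in R$ are gains along a chain, and so are the $v_i$ with $i\notin R$. Thus $\E\sum_iz_i|u_i|\le2W$ and $\E\sum_i(1-z_i)|v_i|\le2W$. Since $\rho/2\le z_i\le1/2$,
\[
\E\|\zeta\|_2^2\le W\,\E\|\zeta\|_1\le6W^2/\rho=\eps/\eta .
\]
Let $Y$ contain $A\setminus B$, and each other element of $X$ independently with probability $\rho$. Its mean indicator vector $y$ lies in $K$, at squared distance at most $k$ from the starting point. By Lemma~\ref{lem:facts}(iii), $\E g(Y)\ge f(A\cup B)-\eps$. A step from $x$ to $x'$ satisfies
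\[
\|x'-y\|_2^2\le\|x-y\|_2^2-2\eta\langle\zeta,y-x\rangle+\eta^2\|\zeta\|_2^2 .
\]
So the average of $\E\langle\zeta,y-x\rangle$ over the rounds is at most $k/(2\eta I)+\eps/2\le\eps$. Average~\eqref{eq:first} over $Y$ and over the rounds. The average of $\E f(B\cup R)$ is then at least $\frac49(f(A\cup B)+f(B)-2\eps)$.

Finally, by Lemma~\ref{lem:facts}(ii) and $\OPT_t\le1$, reducing $B\cup R$ to $k$ elements loses at most $(|B\cup R|-k)^+/k$. Given $x$, the size $|B\cup R|$ has mean at most $(1+5\eps)k$ and variance at most $2k$. So the expected loss is at most $5\eps+\sqrt{2/k}\le6\eps$. \qed

\section{Proof of Lemma~\ref{lem:smooth}}\label{app:smooth}
Treat $a,b,x_g,y_g$ as variables in $[0,1]$. Let $\mu$ be their sum, so that $\mu=|S|/h$ on sets. Put $\omega(\mu)=\ln(1+\mu)/(r(m+2))$, and define $\mu_0$ by $\omega(\mu_0)=4$. All estimates below are on the region $\mu\le\mu_0+2$, with constants depending only on $r$. We write $\partial$ and $\partial'$ for partial derivatives in any two variables, possibly the same one.

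The function $\varphi$ is multilinear, with nonnegative first and nonpositive second partial derivatives. Hence $\partial\partial'F\le0$. Also $\partial F\ge-1$ for the variables $a,b$, and $\partial F\ge0$ for the others. The same holds for $\bar F=F(\bar a,\bar a,\bar x,\bar x)$.

\paragraph{Measuring the imbalance.}
Let $\psi(u)=-\ln(1-\beta u)$, whose first two derivatives are bounded on $[0,1]$. Let $\delta_0=(a-b)/2$ and $\delta_g=(x_g-y_g)/2$. For fixed $R$, put
\[
s=\sum_{g\in R}\psi(x_g),\quad t=\sum_{g\in R}\psi(y_g),\quad \sigma=\sum_{g\in R}\psi(\bar x_g),\quad
P_R=\delta_0^2+\sum_{g\in R}\delta_g^2+(s-t)^2 .
\]
Let $P=\E_RP_R$ and $E=F-\bar F$. We claim that
\begin{equation}\label{eq:est}
|E|=O(P),\qquad |\partial E|+|\partial P|=O(\sqrt P),\qquad |\partial\partial'P|=O(1).
\end{equation}
Let $\Gamma(a,b,s,t)=\frac12(1-b)(a+1-e^{-s})+\frac12(1-a)(b+1-e^{-t})$. Then $E=\E_RE_R$, where $E_R=\Gamma(z)-\Gamma(\bar z)$ for $z=(a,b,s,t)$ and $\bar z=(\bar a,\bar a,\sigma,\sigma)$.

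We have $P_R=O(1)$ and $|s+t-2\sigma|=O(\sum_{g\in R}\delta_g^2)$, so $\|z-\bar z\|=O(\sqrt{P_R})$. By symmetry, $\Gamma_a=\Gamma_b$ and $\Gamma_s=\Gamma_t$ at $\bar z$. Taylor's theorem now gives
\[
E_R=\Gamma_s(\bar z)(s+t-2\sigma)+O(P_R)=O(P_R).
\]
Next, $\partial_aE_R=\Gamma_a(z)-\Gamma_a(\bar z)$, and for $g\in R$ we have $\partial_{x_g}E_R=\Gamma_s(z)\psi'(x_g)-\Gamma_s(\bar z)\psi'(\bar x_g)$. Both are $O(\sqrt{P_R})$. The variables $b$ and $y_g$ are symmetric to these, and groups outside $R$ do not appear. Direct differentiation gives $|\partial P_R|=O(\sqrt{P_R})$ and $|\partial\partial'P_R|=O(1)$. Averaging over $R$ and using $\E_R\sqrt{P_R}\le\sqrt P$ proves~\eqref{eq:est}.

\paragraph{The functions.}
Fix a smooth $\chi_0:\mathbb R\to[0,1]$ that is $0$ on $(-\infty,-1]$ and $1$ on $[0,\infty)$. For a small $\eta>0$, let $\chi(u)=\chi_0(\eta\ln(4u))$, with $\chi(0)=0$. Then $\chi(u)=1$ for $u\ge1/4$, and $\chi(u)=0$ for $u\le\xi:=e^{-1/\eta}/4$. Also $|u\chi'(u)|+|u^2\chi''(u)|=O(\eta)$.

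Let $\hat F=\bar F+\chi(P)E$. It is a convex combination of $F$ and $\bar F$, so it lies in $[0,1]$ everywhere. By~\eqref{eq:est},
\begin{align*}
\partial\hat F&=(1-\chi)\partial\bar F+\chi\,\partial F+O(\eta),\\
\partial\partial'\hat F&=(1-\chi)\partial\partial'\bar F+\chi\,\partial\partial'F
+\chi'\cdot(\partial P\,\partial'E+\partial'P\,\partial E+E\,\partial\partial'P)+\chi''E\,\partial P\,\partial'P\le O(\eta).
\end{align*}
On $[0,\mu_0+2]$, both $\omega'$ and $-\omega''$ are bounded below by a positive constant. So we can fix $\eta$, depending only on $r$, such that $K=\hat F+a+b+\omega(\mu)$ satisfies $\partial K\ge0$ and $\partial\partial'K\le0$ on the region. Define
\[
f=\min\{K,4\}-a-b ,
\]
and define $\bar f$ in the same way with $\bar F$ in place of $\hat F$. Both are nonnegative.

To check submodularity, consider a set $S$, two new elements, and the four sets they span. If $|S|\ge\mu_0h$, then $\min\{K,4\}=4$ on all four sets. Otherwise all four lie in the region, where $K$ is monotone and submodular, and truncation at a constant preserves these properties. Since $a+b$ is modular, $f$ is submodular. The same argument applies to $\bar f$.

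Property (i) is immediate. If $|S|\le k$, then $\omega(\mu)\le1/r$ and the truncation has no effect. If $a=1$ and $b=0$, then $P\ge1/4$, so $\hat F=F$. This proves (ii).

\paragraph{Concentration.}
If $f(S)\ne\bar f(S)$, then $|S|<\mu_0h$ and $P>\xi$. Fix $\pi$ and a set $S$ of this size. Let $n_g$ be the number of pairs of $g$ with exactly one element in $S$, where $g=0$ denotes the head. Then $\sum_gn_g\le\mu_0h$, and $2h\delta_g$ is a sum of $n_g$ independent random signs. So $\delta_g$ is subgaussian with variance parameter $O(n_g/h^2)$.

For fixed $R$, the difference $s-t$ is the sum of the independent symmetric variables $Y_g=\psi(\bar x_g+\delta_g)-\psi(\bar x_g-\delta_g)$. They satisfy $|Y_g|\le2r|\delta_g|$, so
\[
\E e^{\lambda Y_g}=\E\cosh(\lambda Y_g)\le\E\cosh(2r\lambda\delta_g)\le\exp\bigl(\lambda^2r^2n_g/(2h^2)\bigr).
\]
Hence $s-t$ is subgaussian with variance parameter $O(1/h)$.

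A subgaussian variable $Y$ with variance parameter $v$ has $(\E Y^{2q})^{1/q}=O(qv)$ for all $q\ge1$. By Minkowski's inequality, $(\E P^q)^{1/q}\le C_1q/h$ for a constant $C_1$. Markov's inequality with $q=\xi h/(eC_1)$ gives $\Pr[P>\xi]\le e^{-q}$, which proves (iii). \qed

\end{document}
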